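\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\rmD}{{\mathrm D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Leb}{{\mathscr L}^n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbf P}
\newcommand{\T}{{\sf T}}
\newcommand{\essinf}{\mathop{\rm ess\,inf}}

\title{Calculus on tangent spaces and rectifiability\\ of $CD(K,N)$ spaces with $N<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

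\begin{document}
\maketitle

\begin{abstract}
We study the infinitesimal structure of spaces satisfying the curvature-dimension condition of Lott, Sturm and Villani. The main results are:
\begin{itemize}
\item Every $CD(K,N)$ space with $N<4$ is rectifiable, and at almost every point its tangent is unique and is a normed space.
\item For arbitrary finite $N$, the same holds on the part of the space where Cheeger's cotangent bundle has rank at most $2$, or rank larger than $N-1$.
\end{itemize}
Geodesics may branch and the heat flow may be nonlinear. Nothing is assumed on the tangent norms, on uniqueness of tangents, or on the density of the measure.

\textbf{MSC-classification:} 53C23, 49Q22, 30L99, 28A75
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the local structure of metric measure spaces $(X,\sfd,\mm)$ with Ricci curvature bounded from below in the sense of Lott \& Villani \cite{LV} and Sturm \cite{Sturm}. The calculus of Ambrosio, Gigli and Savar\'e \cite{AGS} applies to all these spaces, but a structure theory exists only when the heat flow is linear: $RCD(K,N)$ spaces are rectifiable \cite{MN} and have constant dimension \cite{BS}. Whether every $CD(K,N)$ space is rectifiable is a long-standing open problem, see \cite{MMR}. The class contains all finite-dimensional normed spaces, geodesics may branch, the dimension may vary \cite{Mag}, and the isometric splitting theorem fails.

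We call \emph{rank} at a point the dimension of Cheeger's charts \cite{Cheeger} at that point, and we denote by $X_n$ the set where the rank is $n$. We say that $X_n$ is \emph{regular} if:
\begin{itemize}
\item[(i)] for every $\eps>0$, $\mm$-almost all of $X_n$ is covered by countably many compact sets, each $(1+\eps)$-bi-Lipschitz to a subset of an $n$-dimensional normed space;
\item[(ii)] $\mm\ll\mathscr H^n$ on $X_n$;
\item[(iii)] at $\mm$-a.e.\ $x\in X_n$ the measured Gromov-Hausdorff tangent is unique, and it is an $n$-dimensional normed space with Lebesgue measure.
\end{itemize}

\begin{theorem}[Rectifiability for $N<4$]\label{thm:A}
Let $(X,\sfd,\mm)$ be a $CD(K,N)$ space with $N<4$, not reduced to a point. Then $X=X_1\cup X_2\cup X_3$ up to a negligible set, and $X_1,X_2,X_3$ are regular.
\end{theorem}

The dimension bound enters only through the following volume estimate: for every bounded set there is $C$ such that, for all $y$ in the set,
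\begin{equation}\label{eq:doub}
\mm(B_R(y))\le C(R/r)^s\,\mm(B_r(y))\qquad\text{for }0<r<R\le1.
\end{equation}
A $CD(K,N)$ space satisfies $CD(K,\infty)$ and \eqref{eq:doub} with $s=N$ \cite{Sturm}. Hence Theorem~\ref{thm:A} is a consequence of the next result, which also covers Ahlfors regular spaces of dimension less than $4$, whatever $N$ is.

\begin{theorem}[Low and maximal rank]\label{thm:B}
Let $(X,\sfd,\mm)$ be a $CD(K,\infty)$ space satisfying \eqref{eq:doub}. Then $\mm(X_n)=0$ for $n>s$, and $X_n$ is regular whenever $n\le2$ or $n>s-1$.
\end{theorem}

This does not solve the whole problem: the ranks $3\le n\le N-1$ remain open.

The closest earlier result is due to Magnabosco, Mondino and Rossi \cite{MMR}. They prove rectifiability assuming that tangents are almost everywhere unique and that $\mm$ has positive and finite densities in some dimension less than $5$. The restriction on the dimension is removed by the failure of the $CD$ condition in sub-Finsler Carnot groups \cite{Carnot}. Li \cite{Li} proves rectifiability of $MCP(K,N)$ spaces with finite upper $N$-density. All these theorems need a hypothesis on the density of $\mm$ which does not follow from the curvature condition. Notice that Theorem~\ref{thm:B} is false under $MCP$ alone, since the first Heisenberg group has rank $2$.

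Let us describe the proof, following the order of the sections. In Section~\ref{sec:prel} we recall from \cite{CKS} that the blow-up of a chart is a map $\pi$ from a tangent $Y$ onto a normed space $V$, and that $Y$ is filled by lines in every direction of $V$. We have to show that $\pi$ is injective. There are two obstacles: the rank of $Y$ could be larger than $\dim V$, or the ranks could agree while the fibers are nontrivial, as in the Heisenberg group and in Laakso spaces.

Section~\ref{sec:rank} removes the first obstacle. By the lower semicontinuity of Cheeger's energy \cite{GMS}, a jump of the rank produces a space of $V$-valued random variables on which the $L^1$ and $L^\infty$ norms induce the same quotient norm. We prove by convex geometry that no such space exists if $\dim V\le2$.

In Section~\ref{sec:abp} we prove a Jacobian estimate for the Hopf-Lax semigroup. Estimates of this Alexandrov-Bakelman-Pucci type are known on Riemannian manifolds \cite{WZ} and on $RCD$ spaces \cite{GigliHarm}. Our version needs neither linearity of the Laplacian nor uniqueness of geodesics. It comes from one step of the scheme of \cite{JKO} and from the comparison of ``horizontal'' and ``vertical'' derivatives of \cite{AGS}.

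In Sections~\ref{sec:two} and \ref{sec:top} we apply this estimate to small perturbations of a linear function of $\pi$. Linearizing the curvature condition at a Busemann function is the idea behind the splitting theorems of Gigli \cite{GigliSplit} and Ohta \cite{Ohta}. Here the norm has no smoothness or strict convexity, so the linear function has to be selected with care. In rank at most two we obtain Lipschitz flows preserving differentials. In maximal rank we obtain a continuation principle for locally constant functions. Both force $\pi$ to be injective, and Section~\ref{sec:end} concludes the proof.

\section{Preliminary notions}\label{sec:prel}

\subsection{Curvature bounds}

Throughout, $(X,\sfd)$ is complete and separable, has more than one point, and $\mm$ has full support and is finite on bounded sets. We assume $CD(K,\infty)$ and \eqref{eq:doub}. Then $X$ is proper and geodesic and supports a weak local $(1,1)$-Poincar\'e inequality \cite{Rajala}. We write $\Ent$ for the entropy relative to $\mm$, $|\rmD f|$ for the minimal weak upper gradient, and $a_\pm$ for positive and negative parts. We use the following two results.
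\begin{itemize}
\item[(R1)] \cite[Section 4]{AGMR}. Let $\mu_0,\mu_1$ have finite entropy in a $CD(0,\infty)$ space. Assume that $\mu_1$ has bounded support and density, and that the density of $\mu_0$ is at most $c_1e^{-c_2\sfd^2(\cdot,x_0)}$. Then some $W_2$-geodesic $(\mu_r)$ between them satisfies $\Ent(\mu_r)\le(1-r)\Ent(\mu_0)+r\Ent(\mu_1)$ and has uniformly bounded densities for small $r$.
\item[(R2)] \cite{GMS}. The $CD(K,\infty)$ condition is stable under pointed measured convergence, and along converging sequences of such spaces Cheeger's energies Mosco-converge.
\end{itemize}
We need (R2) in local form. Let the spaces be realized in a common proper space, let $u_k$ be equi-Lipschitz and converge locally uniformly to $u$, and let $\chi$ be Lipschitz with bounded support. Then
\begin{equation}\label{eq:lsc}
\liminf_{k\to\infty}\int\chi^2|\rmD u_k|^2\,\d\mm_k\ge\int\chi^2|\rmD u|^2\,\d\mm_\infty.
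\end{equation}
Indeed, it suffices to apply (R2) to $\chi\,\phi(u_k)$, where $\phi$ is a sawtooth function with $|\phi'|=1$, and to let $\sup|\phi|\to0$.

\subsection{Charts and tangents}

By \cite{Cheeger}, $X$ is covered up to a negligible set by countably many \emph{charts} $(U,\pi)$. Here $\pi:X\to\R^n$ is Lipschitz, and every Lipschitz $f$ has at $\mm$-a.e.\ $x\in U$ a unique covector $\d f(x)$ with
\[
f(y)-f(x)=\d f(x)(\pi(y)-\pi(x))+o(\sfd(x,y)).
\]
The local Lipschitz constant $|\ell|_x$ of $\ell\circ\pi$ at $x$ is a norm on covectors, and $V_x$ denotes $\R^n$ with the dual norm. Moreover $|\rmD f|$ agrees a.e.\ with $|\d f|_x$ and with the local Lipschitz constant. The space $W^{1,2}$ is reflexive, Lipschitz functions are dense in it, and $\d$ extends to it as a local operator. Distance functions show that $n\ge1$.

For a normed space $V$ we denote by $\|\cdot\|$ its norm, by $|\cdot|$ the dual norm, and we set $H(p):=|p|^2/2$ for $p\in V^*$. Given $\pi:Y\to V$ and $v\in V$, a \emph{$v$-line} is a $\|v\|$-Lipschitz curve $\gamma:\R\to Y$ with $\pi(\gamma_t)=\pi(\gamma_0)+tv$.

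\begin{definition}[Models]
A \emph{model} over $V$ is a $CD(0,\infty)$ space $(Y,\sfd,\mm)$, satisfying \eqref{eq:doub} for all points and radii with one constant, together with a $1$-Lipschitz map $\pi:Y\to V$ having this property: for every $v\in V$ there is a shift-invariant measure $\PP_v$ on $v$-lines under which $\gamma_0$ has law $\mm$. The model is \emph{reduced} if $(Y,\pi)$ is a chart.
\end{definition}

The blow-up theorem of Cheeger, Kleiner and Schioppa \cite{CKS} and (R2) give:
\begin{itemize}
\item[(R3)] For $\mm$-a.e.\ $x\in U$, every tangent of $X$ at $x$, with the corresponding blow-up of $\pi-\pi(x)$, is a model over $V_x$.
\end{itemize}
The measure $\PP_v$ is the Alberti representation by lines of \cite{CKS}, with the origin of time distributed according to Lebesgue measure.

In a model, by compactness, a $v$-line passes through every point. So $\ell\circ\pi$ has slope $|\ell|$ everywhere, the differentials of the components of $\pi$ are independent, and the model is reduced if its rank is a.e.\ $n:=\dim V$. For the same reason, if $\pi$ is injective then it is an isometry onto $V$ and $\pi_\sharp\mm$ is translation invariant.

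For Borel $Z\subset V$ and $\|v\|\le1$ we have $\mm(B_1(y)\cap\pi^{-1}(Z))\le\mm(B_2(y)\cap\pi^{-1}(Z+v))$. Averaging in $v$,
\begin{equation}\label{eq:ac}
\mm\big(B_1(y)\cap\pi^{-1}(Z)\big)\le C\,\mm(B_2(y))\,\Leb(Z).
\end{equation}
Comparing with \eqref{eq:doub} we get $n\le s$. By (R3), the rank of $X$, and that of any model, is a.e.\ at most $s$.

In a reduced model $\d f$ takes values in $V^*$, $|\rmD f|=|\d f|$, and $(f\circ\gamma)'=\d f(v)$ along $\PP_v$-a.e.\ line. Therefore
\begin{equation}\label{eq:mean}
\int\d u\,\d\mm=0\qquad\text{for all $u\in W^{1,2}$ with compact support.}
\end{equation}
Given $v$, we denote by $\T_tg(y)$ the conditional expectation of $g(\gamma_0)$ given $\gamma_t=y$, under $\PP_v$.

\subsection{One-sided quadratic points of planar norms}

A norm may have zero or infinite curvature at almost every point. In the plane the next lemma provides a substitute for points of positive curvature.

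\begin{lemma}\label{le:contact}
Let $v',u$ be a basis of a normed plane, and assume that $L(x):=\|v'+xu\|$ is not affine on the open interval $J$. Then there are $v\in v'+Ju$, a unit covector $\ell$ with $\ell(v)=\|v\|$, and $\lambda,\delta_0>0$ such that, possibly replacing $u$ by $-u$, the function $D:=\|\cdot\|-\ell$ satisfies
\begin{align}
D(\xi u+yv)&\le\lambda\xi^2/y&&\text{if }y>0,\ 0\le\xi\le\delta_0y,\label{eq:up}\\
D(\xi u+yv)&\ge\lambda\min\{\xi_-^2/M,\ \delta_0\xi_-\}&&\text{if }M>0,\ y\le M.\label{eq:low}
\end{align}
\end{lemma}
\begin{proof}
Choose differentiability points $x_1<x_2$ in $J$ with $2\lambda:=(L'(x_2)-L'(x_1))/(x_2-x_1)>0$. The right derivative of $L(x)-\lambda x^2$ is upper semicontinuous, the left derivative is lower semicontinuous, and both take one and the same value at $x_1$ and $x_2$. Hence either the former has a maximum, or the latter has a minimum, at an interior point $x_0$. Up to a reflection we are in the first case. Let $v:=v'+x_0u$, and let $\ell$ support the norm at $v$ with $\ell(u)=L'_+(x_0)$. Integrating $L'_+(x)\le\ell(u)+2\lambda(x-x_0)$ we find $D(v+\xi u)\le\lambda\xi^2$ for $0\le\xi\le\delta_0$, and $D(v+\xi u)\ge\lambda\xi^2$ for $-\delta_0\le\xi\le0$. Since $D$ is convex, positively homogeneous and zero at $v$, it is nonincreasing in $y$. Both inequalities follow.
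\end{proof}

\section{The rank does not increase under blow-up}\label{sec:rank}

\subsection{Extensions of a normed space}

\begin{definition}[Extensions]
An \emph{extension} of $V$ consists of a probability space $\Omega$, a linear space $\cB\subset L^\infty(\Omega;V)$ containing the constants, a nonzero linear functional $\tau$ on $\cB$ vanishing on the constants, and a norm on $V\times\R$ such that, with $[b]:=(\E b,\tau(b))$,
\begin{equation}\label{eq:ext}
\|w\|=\min\{\|b\|_\infty:[b]=w\}=\min\{\E\|b\|:[b]=w\}\qquad\text{for all }w\in V\times\R.
\end{equation}
\end{definition}

If $V$ has an extension, so does $V^*$. Indeed, consider the $p\in L^\infty(\Omega;V^*)$ for which there is $\theta\in V^*\times\R$ with $\E p(b)=\theta([b])$ for all $b\in\cB$. The first component of $\theta$ is $\E p$, and constants correspond to $\theta\in V^*\times\{0\}$. By \eqref{eq:ext} we have $|\theta|\le\E|p|$, and by the Hahn-Banach theorem every $\theta$ comes from some $p$ with $\|p\|_\infty\le|\theta|$.

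\begin{theorem}\label{thm:noext}
A normed space of dimension $1$ or $2$ has no extension.
\end{theorem}
\begin{proof}
Assume that an extension exists. Let $\mathcal K$ be the closed unit ball of $V$, and for $v\in\mathcal K$ set $h(v):=\max\{z:\|(v,z)\|\le1\}$. This function is nonnegative and upper semicontinuous. By \eqref{eq:ext}, for each $v\in\mathcal K$ there is a $\mathcal K$-valued $b\in\cB$ with $[b]=(v,h(v))$, and
\begin{equation}\label{eq:h}
\tau(b)\le\E\|b\|\;h\big(\E b/\E\|b\|\big)\qquad\text{for all }b\in\cB\setminus\{0\}.
\end{equation}
In particular $h=0$ at the extreme points of $\mathcal K$. Fix $b_0\in\cB$ with $[b_0]=(0,1)$. If $V=\R$, applying \eqref{eq:h} to the positive variable $b_0+2\|b_0\|_\infty$ gives $1\le0$. So let $\dim V=2$. Passing to $V^*$ if $\mathcal K$ has a corner, we are left with two cases.

\smallskip\noindent\textbf{Case 1: $\partial\mathcal K$ contains a segment.} If $v$ is interior to the segment, the norm is linear near $v$, so $\E\|v+\eps b_0\|=1$ for small $\eps$ and $h(v)\ge\eps$. Thus $\Sigma:=\max_{\partial\mathcal K}h>0$.

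Let $[v_1,v_2]$ be a maximal segment of $\partial\mathcal K$, with length $l\le2$ and unit direction $u$, and let $v=v_1+ru$ belong to it. A $\mathcal K$-valued $b$ with mean $v$ takes values in the segment, so $b-v_1$ is a nonnegative multiple of $u$. Applying \eqref{eq:h} to $b-v_1$, and then to $b-v_2$, we get
\begin{equation}\label{eq:face}
h(v_1+ru)\le\min\{r\,h(u),\ (l-r)\,h(-u)\}\le\Sigma\, l/2.
\end{equation}
The value $\Sigma$ is not attained at an extreme point, so some segment has $l=2$. Then the midpoint $u$ of $[v_2,-v_1]$ lies on $\partial\mathcal K$, and $\mathcal K$ is the parallelogram with vertices $\pm v_1,\pm v_2$.

We may therefore assume $\mathcal K=[-1,1]^2$ and $\Sigma=1$. Subtracting constants we see that $h(1,y)=h(-1,y)$ and $h(x,1)=h(x,-1)$. By \eqref{eq:face},
\[
h(\pm1,y)\le(1-|y|)h(e_2),\qquad h(x,\pm1)\le(1-|x|)h(e_1),
\]
so that $h(e_1)=h(e_2)=1$. Hence there are random variables $\xi_1,\xi_2$ with values in $[-1,1]$ such that $\xi_ie_i\in\cB$ and $[\xi_ie_i]=(0,1)$.

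If $b\in\cB$ is $\mathcal K$-valued with mean $(x,y)$, then $\E\|b\pm2e_1\|=2\pm x$, and \eqref{eq:h} gives $\tau(b)\le2\pm x-|y|$. So $h(x,y)\le2-|x|-|y|$. We apply \eqref{eq:h} once more, to $(\xi_1+\sigma_1,\xi_2+\sigma_2)$ with $\sigma_i\in\{-1,1\}$, and obtain
\[
2\le2\,\E\max\{1+\sigma_1\xi_1,\ 1+\sigma_2\xi_2\}-2 .
\]
Thus $\max\{\sigma_1\xi_1,\sigma_2\xi_2\}=1$ almost surely for all four choices of signs. This is absurd.

\smallskip\noindent\textbf{Case 2: $\mathcal K$ is smooth and strictly convex.} Fix a scalar product and let $u\in\partial\mathcal K$ be a point farthest from the origin, so that $\langle b-u,b-u\rangle\le2\langle u,u-b\rangle$ for $b\in\mathcal K$. If $b$ is $\mathcal K$-valued with mean $(1-\delta)u$, it follows that $\tau(b)=\tau(b-u)\le C\,\E\|b-u\|\le C\sqrt\delta$. The same holds for $-u$, so
\begin{equation}\label{eq:sqrt}
h(\pm(1-\delta)u)\le C\sqrt\delta.
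\end{equation}
Let $v'\in\partial\mathcal K$ be a point where the tangent is parallel to $u$. Apply Lemma~\ref{le:contact} with $J=(-\eta,\eta)$, $\eta$ small. By smoothness, $\ell(u)\to0$ as $\eta\to0$. Below, $C$ does not depend on $\eta$, nor on the parameters $k$ and $\beta$.

Choose $C_1$ such that $b_0+C_1u$ has nonnegative $u$-coordinate in the basis $u,v$. For small $\beta>0$ put $b':=v+\beta(b_0+C_1u)$. By \eqref{eq:up}, $\E\|b'\|\le\E\ell(b')+C\lambda\beta^2$. By \eqref{eq:ext} there is $b\in\cB$ with $[b]=[b']$ and $\ell(b)\le\|b\|\le\E\ell(b)+C\lambda\beta^2$ almost surely. Consequently
\[
\E D(b)\le C\lambda\beta^2,\qquad \E|\ell(b)-\E\ell(b)|\le C\lambda\beta^2 .
\]
Write $\tilde b:=(b-\E b)/\beta=\xi u+yv$, so that $[\tilde b]=(0,1)$. Given $k\ge1$, for $\beta$ small enough the first inequality and \eqref{eq:low} give $\E\min\{\xi_-^2,2^k\xi_-\}\le C$. In particular $\E|\xi|=2\E\xi_-\le C$, and then the second inequality gives $\E|y|\le C(|\ell(u)|+\lambda\beta)$.

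Since $\sum_{j=1}^k2^j(\xi+2^j)_-\le2\min\{\xi_-^2,2^k\xi_-\}$, some $\Lambda\in\{2,\dots,2^k\}$ satisfies $\Lambda\,\E(\xi+\Lambda)_-\le C/k$. We have $\E\|\tilde b+\Lambda u\|=\Lambda+\Delta$ with $0\le\Delta\le2\E(\xi+\Lambda)_-+C\E|y|$. By \eqref{eq:h} and \eqref{eq:sqrt},
\[
1=\tau(\tilde b+\Lambda u)\le C\sqrt{(\Lambda+\Delta)\Delta},\qquad
\Lambda\Delta\le \frac Ck+C2^k\big(|\ell(u)|+\lambda\beta\big).
\]
Choosing $k$ large, then $\eta$ small, and then $\beta$ small, we reach a contradiction.
\end{proof}

\begin{remark}[The role of constants]
The protocol of Toner and Bacon \cite{TB} provides, for unit vectors $\theta,w$ of Euclidean $\R^3$, random unit covectors $p_\theta$ and random unit vectors $b_w$ of the plane with the sup norm such that $\E p_\theta(b_w)=\theta\cdot w$. So a random plane can reproduce a three-dimensional norm. The constants, which below come from the chart, are what rules this out.\hfill$\blacksquare$
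\end{remark}

\subsection{Tangents are reduced}

\begin{theorem}\label{thm:reduced}
Let $(U,\pi)$ be a chart of dimension $n$, with $n\le2$ or $n>s-1$. Then for $\mm$-a.e.\ $x\in U$ every tangent at $x$ is a reduced model over $V_x$.
\end{theorem}
\begin{proof}
If $n>s-1$ this follows from the bound $s$ on the rank of a model. Let $n\le2$. Let $x$ be a density point of $U$ at which (R3) holds and the norm $|\cdot|_x$ is approximately continuous, and set $V:=V_x$.

Suppose that a tangent $Y$ has rank larger than $n$ on a set of positive measure. Complete $\pi$ to a chart of $Y$, blow up again using (R3), and keep $n+1$ components. We obtain a model $Y'$, a normed space $W$ of dimension $n+1$ with $V^*\subset W^*$ isometrically, and a map $\bar\pi:Y'\to W$ such that $\theta\circ\bar\pi$ is $|\theta|$-Lipschitz with $|\rmD(\theta\circ\bar\pi)|=|\theta|$ for every $\theta\in W^*$.

By a diagonal argument $Y'$ is the limit of pointed rescalings $(X^k,\mm_k)$ of $X$ with two properties. First, for $\ell\in V^*$ the rescalings of $\ell\circ\pi$ converge to $\ell\circ\bar\pi$, up to constants. Second, outside sets of locally vanishing measure we are in $U$ and the cotangent norm tends uniformly to that of $V^*$. The latter can be arranged because $x$ is a point of density and of approximate continuity, and the second blow-up factor is chosen before the first.

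For $\theta$ in a countable dense subset of $W^*$, McShane's extension gives $|\theta|$-Lipschitz functions $u_\theta^k$ on $X^k$ converging to $\theta\circ\bar\pi$. Fix a Lipschitz cut-off $\chi$ which is positive at the base point. Consider the joint law of $(\d u^k_\theta)_\theta$ under the normalization of $\chi^2\mm_k$, setting the differentials to zero on the exceptional sets. A subsequence converges to the law of random covectors $p_\theta\in V^*$. We have $|p_\theta|\le|\theta|$ and, by \eqref{eq:lsc},
\begin{equation}\label{eq:young}
\E\Big|\ell+\sum_ic_ip_{\theta_i}\Big|^2\ge\Big|\ell+\sum_ic_i\theta_i\Big|^2
\end{equation}
for all $\ell\in V^*$ and all finite sums. Hence $\ell+\sum c_ip_{\theta_i}\mapsto\ell+\sum c_i\theta_i$ is a well defined linear contraction $p\mapsto[p]$ from a subspace $\mathcal G\subset L^2(\Omega;V^*)$ onto $W^*$.

Say that $b\in L^2(\Omega;V)$ \emph{represents} $w\in W$ if $\E p(b)=[p](w)$ for all $p\in\mathcal G$. Testing with the $p_\theta$ we get $\|w\|\le\E\|b\|$. By the Hahn-Banach theorem every $w$ has a representative with $\E\|b\|^2\le\|w\|^2$, which then has constant norm $\|w\|$.

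Let $\cB$ be the space of bounded representatives. If $[p]=0$, then \eqref{eq:young} gives $\E H(\ell+\eps p)\ge H(\ell)$ for $\eps\in\R$. So $\E p$ annihilates $\nabla H(\ell)$ at every differentiability point $\ell$, and $\E p=0$. This means that $\cB$ contains the constants. Finally, testing with constant covectors shows that $\E b$ is the image of $w$ under the projection $W\to V$. Thus $W$ is the direct sum of the vectors represented by constants and of the kernel of this projection. We have built an extension of $V$, contradicting Theorem~\ref{thm:noext}.
\end{proof}

\section{A Jacobian estimate for the Hopf-Lax semigroup}\label{sec:abp}

From now until Section~\ref{sec:end}, $(Y,\sfd,\mm,\pi)$ is a reduced model. We consider functions $f=\ell\circ\pi+w$, where $\ell\in V^*$ and $w\in W^{1,2}\cap L^\infty$ has compact support. For $\kappa\in L^\infty$ we write $\Delta f\le\kappa$ if
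\begin{equation}\label{eq:super}
\int\max_{b\in\partial H(\d f)}\d\rho(b)\,\d\mm\ge-\int\kappa\rho\,\d\mm
\end{equation}
for all nonnegative $\rho\in W^{1,2}\cap L^\infty$ with compact support. For $t>0$ we set
\[
c(x,y):=\frac{\sfd^2(x,y)}{2t},\qquad f_t(y):=\essinf_x\{f(x)+c(x,y)\},\qquad w_t:=f_t-\ell\circ\pi+tH(\ell).
\]
Then $f_t$ is the Hopf-Lax evolution of the essential lower semicontinuous envelope of $f$, and it is locally Lipschitz in $(t,y)$. The function $w_t$ has compact support, and it is nonpositive if $w$ is. Since $\pi$ is $1$-Lipschitz,
\begin{equation}\label{eq:excess}
f(x)+c(x,y)-f_t(y)\ge w(x)-w_t(y).
\end{equation}

\begin{theorem}[Jacobian estimate]\label{thm:abp}
Let $\Delta f\le\kappa$, let $A$ be compact and let $S$ be a Borel set. Assume that for some $\eta>0$ we have $f(x)+c(x,y)\ge f_t(y)+\eta$ for all $y\in A$ and a.e.\ $x\notin S$. Then
\[
\mm(A)\le\int_Se^{t\kappa}\,\d\mm .
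\]
\end{theorem}
\begin{proof}
Assume $\mm(A)>0$, let $\mu_1$ be the normalized restriction of $\mm$ to $A$, and fix $x_0\in A$. For small $\delta>0$ we minimize
\begin{equation}\label{eq:jko}
\int\big(f(x)+c(x,y)\big)\,\d\boldsymbol\gamma+\delta\,\Ent(\mu_0)
\end{equation}
among plans $\boldsymbol\gamma$ with second marginal $\mu_1$, where $\mu_0=\rho_0\mm$ denotes the first marginal. The function $f$ has linear growth and $\Ent(\mu)\ge-C-\int\sfd^2(\cdot,x_0)\,\d\mu$. So along a minimizing sequence the second moments and the entropies are bounded, the densities are weakly compact in $L^1$, and a minimizer exists. It is an optimal plan; put $W:=W_2(\mu_0,\mu_1)$.

\smallskip\noindent\textbf{Step 1: first variation.} Let $\varphi:=f+\delta\log\rho_0$ and $\psi(y):=\essinf_x\{\varphi(x)+c(x,y)\}$. For $y$ in an arbitrary Borel subset of $A$, replace the conditional law $\boldsymbol\gamma_y$ by the normalized restriction of $\mm$ to a bounded set $E$, and differentiate \eqref{eq:jko} along the segment towards the new plan. By monotone convergence we get, for $\mu_1$-a.e.\ $y$,
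\[
\int\big(\varphi+c(\cdot,y)\big)\,\d\boldsymbol\gamma_y\le\frac1{\mm(E)}\int_E\big(\varphi+c(\cdot,y)\big)\,\d\mm .
\]
Hence $\rho_0>0$ a.e. Letting $E$ vary among countably many intersections of balls with sublevels of $\varphi$, we find $\varphi(x)+c(x,y)=\psi(y)$ for $\boldsymbol\gamma$-a.e.\ $(x,y)$. Therefore
\[
\varphi=\sup_{y\in A}\{\psi(y)-c(\cdot,y)\}\qquad\mm\text{-a.e.}
\]
As $\psi$ is bounded from above on $A$, the density $\rho_0$ has Gaussian decay and $\varphi$ is locally Lipschitz. For $\boldsymbol\gamma$-a.e.\ $(x,y)$ the descending slope of $\varphi$ at $x$ is at most $\sfd(x,y)/t$. At differentiability points this slope equals $|\d\varphi|$, so
\begin{equation}\label{eq:speed}
\int H(\d\varphi)\,\d\mu_0\le\frac{W^2}{2t^2}.
\end{equation}

\noindent\textbf{Step 2: convexity of the entropy.} Let $(\mu_r)$ be given by (R1). Comparing $\mu_0$ with $\mu_r$ in \eqref{eq:jko},
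\[
\delta\big(\Ent(\mu_1)-\Ent(\mu_0)\big)\ge\frac\delta r\big(\Ent(\mu_r)-\Ent(\mu_0)\big)\ge\frac{W^2}t\Big(1-\frac r2\Big)-\frac1r\int f\,\d(\mu_r-\mu_0).
\]
For small $r$ the geodesic lifts to a test plan. The weak upper gradient property \cite[Section 5]{AGS} and Young's inequality give
\[
\frac1r\int f\,\d(\mu_r-\mu_0)\le\frac{W^2}{2t}+\frac tr\int_0^r\!\!\int H(\d f)\,\d\mu_{r'}\,\d r'.
\]
Now $H(\d f)-H(\ell)\in L^1$, and the densities of $\mu_{r'}$ converge weakly$^*$ in $L^\infty$ to $\rho_0$. Letting $r\downarrow0$, and using \eqref{eq:speed} and the convexity of $H$, we obtain
\[
\Ent(\mu_1)-\Ent(\mu_0)\ge\frac t\delta\int\big(H(\d\varphi)-H(\d f)\big)\rho_0\,\d\mm\ge t\int\max_{b\in\partial H(\d f)}\d\rho_0(b)\,\d\mm .
\]
By the Gaussian decay, \eqref{eq:super} extends to $\rho=\rho_0$ with a cut-off argument. Thus
\begin{equation}\label{eq:entropy}
\Ent(\mu_0)-t\int\kappa\,\d\mu_0\le-\log\mm(A).
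\end{equation}

\noindent\textbf{Step 3: the limit $\delta\downarrow0$.} Partitioning $A$ into finitely many small pieces, we find competitors with finite entropy for which $\int(f+c-f_t)\,\d\boldsymbol\gamma$ is arbitrarily small. With the lower bound on the entropy, this shows that the same integral tends to $0$ along the minimizers. The integrand is nonnegative, and for $x\notin S$ it is at least a positive multiple of $g(x):=1+\sfd^2(x,x_0)$. So $\int_{Y\setminus S}g\,\d\mu_0\to0$.

We now use $\Ent(\mu_0)\ge\int U\,\d\mu_0-\log\int e^U\,\d\mm$, with $U=t\kappa$ on $S$ and $U=t\kappa-\Lambda g$ elsewhere. Together with \eqref{eq:entropy} this gives $\mm(A)\le\int e^U\,\d\mm$ as $\delta\downarrow0$. We conclude by letting $\Lambda\to\infty$.
\end{proof}

\section{Rigidity in rank at most two}\label{sec:two}

\begin{theorem}\label{thm:two}
In a reduced model over a space of dimension $n\le2$, the map $\pi$ is injective.
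\end{theorem}

\subsection{Choice of the directions}

We call a unit vector $v$ \emph{admissible} if there are a unit covector $\ell$ with $\ell(v)=1$, a covector $q_1$, a vector $e$ such that $v,e$ span $V$, and constants $c_0,C>0$ for which $B(q):=H(\ell+q)-H(\ell)-q(v)$ satisfies
\begin{align}
B(\eps(q_1+q))&\le C\eps^2&&\text{for $|q|\le2$ and small $\eps>0$,}\label{eq:Bup}\\
B(q)&\ge c_0\big(q(v)^2+q(e)_-^2\big)&&\text{for all }q\in V^*.\label{eq:Blow}
\end{align}
If $v$ is admissible, so is $-v$.

\begin{lemma}\label{le:adm}
If $n\le2$, then $V$ has a basis of admissible vectors.
\end{lemma}
\begin{proof}
For $n=1$ take $q_1=0$ and $e=0$. For $n=2$, Lemma~\ref{le:contact} applied to the dual norm provides, after a normalization, unit $\ell$ and $v$ with $\ell(v)=1$ and a covector $q_0$, such that $D(p):=|p|-p(v)$ satisfies \eqref{eq:up} and \eqref{eq:low} at $p=\xi q_0+y\ell$. Let $e$ be defined by $\ell(e)=0$ and $q_0(e)=1$. We have
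\[
B(q)=\tfrac12(|\ell+q|-1)^2+D(\ell+q),\qquad q(v)=(|\ell+q|-1)-D(\ell+q).
\]
So \eqref{eq:Bup} holds when $q_1$ is a large multiple of $q_0$, and \eqref{eq:Blow} holds for $q$ in bounded sets. For large $q$ it is obvious.

The covectors which do not attain their norm at $\pm v$ form two open sectors. If the dual norm is not linear on them, we repeat the construction there and get a second, independent vector. Otherwise the unit ball is a parallelogram. In that case each vertex is admissible: take for $\ell$ the covector supporting an adjacent side.
\end{proof}

\subsection{Regularity of the flows}

\begin{proposition}\label{prop:flow}
Let $v$ be admissible and let $g$ be Lipschitz. For every $t\in\R$ the function $\T_tg$ has a Lipschitz representative, with constant at most $C\,{\rm Lip}(g)$, and
\begin{equation}\label{eq:comm}
\d\T_tg=\T_t(\d g),\qquad\partial_t\T_tg=-\T_t(\d g(v)).
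\end{equation}
\end{proposition}
\begin{proof}
The last identity follows from the shift invariance of $\PP_v$. Reversing the lines we may assume $t>0$. In the first three steps $g$ is nonpositive and $1$-Lipschitz, and it vanishes outside a bounded open set $O$.

\smallskip\noindent\textbf{Step 1: regularization.} Put $\ell_\eps:=\ell+\eps q_1$. For compactly supported $u\in W^{1,2}$ set
\[
\cE(u):=\int\big(H(\ell_\eps+\d u)-H(\ell_\eps)\big)\,\d\mm=\int\big(B(\eps q_1+\d u)-B(\eps q_1)\big)\,\d\mm .
\]
The two expressions agree by \eqref{eq:mean}, which also gives $\cE\ge0$ by convexity. By locality $\cE(u)=\cE(u_+)+\cE(-u_-)$. By \eqref{eq:Bup}, $\cE(\eps g)+\cE(2\eps g)\le C\eps^2\mm(O)$.

Let $\sigma:=\eps^{1/4}$, and let $w$ be the minimizer of
\[
\cE(w)+\frac1{2\sigma}\int(w-\eps g)^2\,\d\mm
\]
among nonpositive $w\in W^{1,2}$ vanishing outside $O$. By truncation $|w|\le\eps\|g\|_\infty$, and by comparison with $\eps g$ we see that $w/\eps\to g$ in $L^2$. Define
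\[
f:=\ell_\eps\circ\pi+w,\qquad\kappa:=\sigma^{-1}(w-\eps g)\mathbf 1_{\{w<0\}},\qquad\text{so that }\|\kappa\|_\infty=O(\eps^{3/4}).
\]
For $\rho\ge0$ and $r>0$, the function $\min\{w+r\rho,0\}$ is a competitor with energy at most $\cE(w+r\rho)$. Letting $r\downarrow0$ we get $\Delta f\le\kappa$. The variation of $w$ towards $2\eps g$ gives $\sigma^{-1}\int(w-\eps g)(w-2\eps g)\,\d\mm\le\cE(2\eps g)$. Since $(w-\eps g)(-w)\le(w-\eps g)(w-2\eps g)$, we deduce
\begin{equation}\label{eq:kw}
\int\kappa|w|\,\d\mm\le C\eps^2\mm(O).
\end{equation}

\noindent\textbf{Step 2: energy estimate.} Let $w_t$ be as in Section~\ref{sec:abp}, with $\ell_\eps$ in place of $\ell$. By \eqref{eq:excess}, Theorem~\ref{thm:abp} applies to $A=\{w_t\le a\}$ and $S=\{w<a'\}$ for $a<a'<0$. Therefore
\[
\mm(\{w_t\le a\})\le\int_{\{w\le a\}}e^{t\kappa}\,\d\mm\qquad\text{for all }a<0 .
\]
For fixed $t$ and small $\eps$ this gives $\mm(\{w_t<0\})\le2\mm(O)$. Integrating in $a$ and using \eqref{eq:kw},
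\begin{equation}\label{eq:mass}
\int|w_t|\,\d\mm-\int|w|\,\d\mm\le\int|w|(e^{t\kappa}-1)\,\d\mm\le Ct\eps^2\mm(O)+o(\eps^2).
\end{equation}
The subsolution property of the Hopf-Lax semigroup \cite[Section 3]{AGS} reads $\partial_tw_t+H(\ell_\eps+\d w_t)-H(\ell_\eps)\le0$, and $w_t\le w+tH(\ell_\eps)$ a.e. Hence $\int_0^T\cE(w_t)\,\d t$ is at most the left hand side of \eqref{eq:mass} at $t=T$. Setting $G_t^\eps:=w_t/\eps$, from \eqref{eq:Bup} and \eqref{eq:Blow} we get
\begin{equation}\label{eq:energy}
\limsup_{\eps\downarrow0}\int_0^T\!\!\int\big(\d G^\eps_t(v)^2+\d G^\eps_t(e)_-^2\big)\,\d\mm\,\d t\le CT\,\mm(O).
\end{equation}

Along $\PP_v$-a.e.\ line we have $w_t(\gamma_t)\le w(\gamma_0)+tB(\eps q_1)$, and both functions vanish outside a fixed set of lines of finite measure. With \eqref{eq:Bup} and \eqref{eq:mass} this shows that $w_t(\gamma_t)-w(\gamma_0)=O(\eps^2)$ in $L^1(\PP_v)$. So $G_t^\eps\to G_t:=\T_tg$ in $L^1$, and
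\begin{equation}\label{eq:det}
\T_tg(\gamma_t)=g(\gamma_0)\qquad\PP_v\text{-a.e.}
\end{equation}
By linearity and approximation, \eqref{eq:det} holds for every locally bounded Borel function $g$.

\smallskip\noindent\textbf{Step 3: Sobolev regularity.} By Fatou's lemma, for a.e.\ $t$ the inner integral in \eqref{eq:energy} is bounded along a subsequence. We may assume that $\d G^\eps_t(e)_-\rightharpoonup\zeta$ in $L^2$. Then the functional $\partial_eG_t:\phi\mapsto-\int G_t\,\d\phi(e)\,\d\mm$, defined on compactly supported Lipschitz functions, satisfies $\partial_eG_t\ge-\zeta$.

The same argument applies to a multiple of $-g-\|g\|_\infty\chi$, where $\chi$ is a cut-off equal to $1$ on a large ball. Near the support of $G_t$, the image of this function under $\T_t$ is $-G_t-\|g\|_\infty$. So $\partial_eG_t$ is also bounded from above by an $L^2$ function, and $\partial_eG_t\in L^2$. It follows that $\d G_t^\eps(e)_+$ converges in the sense of measures to $\partial_eG_t+\zeta\in L^2$.

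Since $v,e$ span $V$, any weak limit of the measures $|\d G^\eps_t|\mm$ has an $L^2$ density. The Poincar\'e inequality passes to the limit with this density on the right hand side, whence $G_t\in W^{1,2}$ by \cite{HK,Shan}. By lower semicontinuity and scaling, for every nonpositive Lipschitz $g$ vanishing outside $O$,
\begin{equation}\label{eq:final}
\int_0^T\!\!\int\big(\d\T_tg(v)^2+\d\T_tg(e)_-^2\big)\,\d\mm\,\d t\le CT\,{\rm Lip}(g)^2\,\mm(O).
\end{equation}

\noindent\textbf{Step 4: localization.} Let now $g$ be any Lipschitz function. By Step~3 and linearity, $\T_tg\in W^{1,2}_{\rm loc}$ for a.e.\ $t$. Put $q_t:=\d\T_tg(\gamma_t)-\d g(\gamma_0)$, and let $\Theta(x)$ be the conditional expectation of $\int_0^T(q_t(v)^2+q_t(e)_-^2)\,\d t$ given $\gamma_0=x$.

Fix $\eta>0$. By differentiability, almost all of $Y$ is covered by countably many sets $E$ on each of which, for some $\ell'\in V^*$, we have $|\d g-\ell'|\le\eta$ and $g-\ell'\circ\pi$ is $2\eta$-Lipschitz. Given a ball $B_r(x)$, there is a nonpositive $C\eta$-Lipschitz function $\hat g$ vanishing outside $B_{2r}(x)$ and equal to $g-\ell'\circ\pi$ plus a constant on $E\cap B_r(x)$. By \eqref{eq:det} and locality, $\d\T_t\hat g(\gamma_t)=\d\T_tg(\gamma_t)-\ell'$ for a.e.\ line with $\gamma_0\in E\cap B_r(x)$. So \eqref{eq:final} gives
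\[
\int_{E\cap B_r(x)}\Theta\,\d\mm\le CT\eta^2\,\mm(B_{2r}(x)).
\]
By Lebesgue's differentiation theorem and the arbitrariness of $\eta$, we get $\Theta=0$. Thus $q_t(v)=0$ and $q_t(e)\ge0$. Changing $g$ into $-g$ we conclude that $q_t=0$.

This proves the first identity in \eqref{eq:comm} for a.e.\ $t$. In a geodesic doubling space with a Poincar\'e inequality, $|\rmD\T_tg|\le{\rm Lip}(g)$ yields the Lipschitz bound. Both properties extend to all $t$, because $t\mapsto\T_t$ is strongly continuous in $L^1_{\rm loc}$ and $\d$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $v_1,v_2$ be an admissible basis (for $n=1$ we omit $v_2$), with operators $\T^1,\T^2$. For $g$ Lipschitz and $a=a_1v_1+a_2v_2$, set $F(a,y):=\T^1_{a_1}\T^2_{a_2}g(y)$. By Proposition~\ref{prop:flow}, $F$ is Lipschitz on $V\times Y$ and
\[
\d_yF=\T^1_{a_1}\T^2_{a_2}(\d g)=-\partial_aF .
\]
After a mollification in $a$, the chain rule shows that $y\mapsto F(a+\pi(y),y)$ has zero differential, so it is constant. This property passes back to $F$. If $\pi(y)=\pi(y')$, choosing $a=-\pi(y)$ we get $g(y)=g(y')$. Since $g$ is arbitrary, $y=y'$.
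\end{proof}

\section{Rigidity in maximal rank}\label{sec:top}

\begin{theorem}\label{thm:top}
In a reduced model over a space of dimension $n>s-1$, the map $\pi$ is injective.
\end{theorem}

\subsection{Sheets}

If $D\subset V$ is open and convex, we call \emph{sheets} over $D$ the connected components of $\pi^{-1}(D)$. They are open and relatively closed. A line stays in the same sheet as long as its projection stays in $D$. Hence, for a bounded sheet $O$, there is a constant $m_O$ with $\pi_\sharp(\mm|_O)=m_O\Leb|_D$.

Let $n>s-1$, and let $O$ be the sheet over $B_r(\pi(y))$ containing $y$. If $O\not\subset B_R(y)$, with $8r\le R\le1/2$, then $O\cap B_R(y)$ contains at least $R/4r$ points at mutual distance at least $2r$. The balls of radius $r$ centered at these points are disjoint and project into $B_{2r}(\pi(y))$. So \eqref{eq:doub} and \eqref{eq:ac} give $R\,r^{s-1}\le Cr^n$. Therefore
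\begin{equation}\label{eq:light}
\text{the diameter of the sheets over balls of radius $r$ tends to $0$ uniformly as $r\downarrow0$.}
\end{equation}

\subsection{Continuation of sheets}

We fix a scalar product to identify $V$ and $V^*$ with $\R^n$. By Mignot's theorem \cite{Mignot}, for a.e.\ $\ell$ the gradient $v=\nabla H(\ell)$ exists, and there is a symmetric matrix $M\ge0$ with
\begin{equation}\label{eq:mignot}
\partial H(\ell+q)\subset v+Mq+B_{o(|q|)}(0)\qquad\text{as }q\to0 .
\end{equation}
We call such $v$ \emph{regular}. Regular vectors span $V$, and their set is symmetric.

\begin{proposition}\label{prop:sheet}
Let $v$ be regular and $t>0$. Let $O$ be a bounded sheet over $D$, and let $a_0\in D$. Then there is a neighbourhood $D'$ of $a_0$ such that, on $\pi^{-1}(D'+tv)$, the function $\T_t\mathbf 1_O$ agrees a.e.\ with a locally constant $\{0,1\}$-valued function.
\end{proposition}
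\begin{proof}
We assume $a_0=0$.

\smallskip\noindent\textbf{Step 1: a potential on $V$.} Let $B_\eps(p):=\eps^{-2}(H(\ell+\eps p)-H(\ell)-\eps p(v))$, and let $\phi_\eps$ be the Legendre transform of $\frac12p\cdot p+B_\eps(p)$. Then $\phi_\eps$ is convex and $C^{1,1}$. The map $U(a):=a-\nabla\phi_\eps(a)$ is Lipschitz uniformly in $\eps$, and $U\in\partial B_\eps(\nabla\phi_\eps)$. In particular $U\cdot\nabla\phi_\eps\ge0$. By \eqref{eq:mignot}, $\phi_\eps$ converges locally uniformly to $\phi_0(a):=\frac12a\cdot(I+M)^{-1}a$.

Fix $r>0$ with $\{\phi_0\le4r\}\subset D$, and set
\[
S_0:=\{\phi_0\le2r\},\qquad D':=\{\phi_0<r\},\qquad Q:=\ell+\eps(\phi_\eps-3r).
\]
We have $v+\eps U\in\partial H(\nabla Q)$. For small $\eps$ the map $\Psi(a):=a+t(v+\eps U(a))$ is bi-Lipschitz, $\Psi(S_0)\supset D'+tv$, and
\begin{equation}\label{eq:jac}
\Leb(\Psi(S_0))=\int_{S_0}e^{t\eps\,{\rm div}\,U}\,\d\Leb+O(\eps^2).
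\end{equation}
Let $Q_t$ be the Hopf-Lax evolution of $Q$ on $V$. By convexity, $a$ is a minimizer in the definition of $Q_t(\Psi(a))$, and $\nabla Q$ takes the same value at all minimizers. By \eqref{eq:mignot}, the other minimizers lie within $o(\eps)$ of $a$, uniformly for $a\in S_0$. Moreover
\begin{equation}\label{eq:neg}
Q_t(\Psi(a))-\ell(\Psi(a))+tH(\ell)=\eps(\phi_\eps(a)-3r)+O(\eps^2)<0\qquad\text{for }a\in S_0 .
\end{equation}

\noindent\textbf{Step 2: a potential on $Y$.} Let $w:=\eps\min\{\phi_\eps\circ\pi-3r,0\}$ on $O$ and $w:=0$ elsewhere. This function is Lipschitz, with compact support in $O$. We claim that $f:=\ell\circ\pi+w$ satisfies $\Delta f\le\kappa$, where $\kappa:=\eps\mathbf 1_{\{w<0\}}({\rm div}\,U)\circ\pi$.

Take $b:=v+\eps\mathbf 1_{\{w<0\}}U\circ\pi\in\partial H(\d f)$ and $\chi_j:=\min\{1,j|w|\}$. Then $\d\chi_j(U\circ\pi)\le0$. By \eqref{eq:mean} and the chain rule, which is available thanks to \eqref{eq:ac},
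\[
\int\chi_j\,\d\rho(U\circ\pi)\,\d\mm\ge-\int\chi_j\rho\,({\rm div}\,U)\circ\pi\,\d\mm\qquad\text{for }\rho\ge0 .
\]
Letting $j\to\infty$ and using $\int\d\rho(v)\,\d\mm=0$, we obtain the claim.

\smallskip\noindent\textbf{Step 3: two sets with controlled minimizers.} Let
\[
A_1:=\{y:\ \pi(y)\in\Psi(S_0),\ f_t(y)\le Q_t(\pi(y))\}.
\]
By \eqref{eq:neg} we have $w_t<0$ on $A_1$, so $A_1$ is compact. By \eqref{eq:excess}, the minimizers in the definition of $f_t(y)$, $y\in A_1$, lie in $\{w<0\}$, where $f=Q\circ\pi$. Their projections are then minimizers for $Q_t(\pi(y))$, and so lie within $o(\eps)$ of $S_0$. We also have
\begin{equation}\label{eq:A1}
\mm(A_1\cap\pi^{-1}(Z))\ge m_O\Leb(Z)\qquad\text{for all compact }Z\subset\Psi(S_0).
\end{equation}
To see this, cover $Z$ by the cubes of a fine grid which meet it, and pick in each cube $I$ a point $\Psi(a)\in Z$. The $(v+\eps U(a))$-lines starting in $O$ and lying over $I$ at time $t$ have total mass $m_O\Leb(I)$. At their endpoints $f_t\le Q_t\circ\pi$, up to an error which vanishes with the mesh. Letting the mesh tend to $0$ we get \eqref{eq:A1} by compactness.

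Let $E$ be the compact set of points $\gamma_t$, where $\gamma$ is a $v$-line with $\gamma_0\in O\cap\pi^{-1}(\overline{D'})$. On $E$ we have $w_t\le-2r\eps+o(\eps)$, and $w_t$ is Lipschitz uniformly in $\eps$. So there is $c_0>0$ such that $w_t\le-\frac32r\eps$ on the closed $c_0\eps$-neighbourhood $A_2$ of $E$. By \eqref{eq:excess}, the minimizers for points of $A_2$ lie in $O\cap\pi^{-1}(S_0)$.

\smallskip\noindent\textbf{Step 4: conclusion.} We apply Theorem~\ref{thm:abp} with $A=A_1\cup A_2$, and with $S$ the part of $O$ over an open $o(\eps)$-neighbourhood of $S_0$. The number $\eta$ exists by continuity and compactness. By \eqref{eq:jac},
\[
\mm(A_1\cup A_2)\le m_O\Leb(\Psi(S_0))+o(\eps).
\]
Put $Y':=\pi^{-1}(D'+tv)$. Subtracting \eqref{eq:A1} for $Z=\Psi(S_0)\setminus(D'+tv)$, we get
\[
\mm(A_2\cap Y')\le m_O\Leb(D')+o(\eps).
\]
On the other hand $\T_t\mathbf 1_O\le\mathbf 1_E$ a.e.\ on $Y'$, and $\int_{Y'}\T_t\mathbf 1_O\,\d\mm=m_O\Leb(D')$. Hence $\T_t\mathbf 1_O=\mathbf 1_E$ a.e.\ on $Y'$, and $\mm((A_2\setminus E)\cap Y')=o(\eps)$. So the functions $(1-\sfd(\cdot,E)/c_0\eps)_+$ converge to $\mathbf 1_E$, while their gradients tend to $0$ in $L^1(Y')$. By the Poincar\'e inequality, $\mathbf 1_E$ is a.e.\ constant on small balls of $Y'$.
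\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $D$ be open and convex, let $u:\pi^{-1}(D)\to\{0,1\}$ be locally constant, and let $v$ be regular. By \eqref{eq:light}, near any point over $D+tv$ the function $\T_tu$ only depends on the values of $u$ on finitely many bounded sheets over a small ball. By Proposition~\ref{prop:sheet}, applied to $v$ or $-v$, for every $t\in\R$ it has a locally constant $\{0,1\}$-valued representative on $\pi^{-1}(D+tv)$.

These functions agree on the overlaps. Indeed, if $\pi(\gamma_0)\in(D+tv)\cap(D+t'v)$, then $u(\gamma_{-t})=u(\gamma_{-t'})$ by the convexity of $D$. So $u$ extends to a locally constant function over the convex set $D+\R v$. Repeating the argument along a basis of regular vectors, we extend $u$ to the connected space $Y$. Hence $u$ is constant.

If two distinct points had the same image, by \eqref{eq:light} they would lie in different sheets over a small ball. The characteristic function of one of these sheets would give a contradiction.
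\end{proof}

\section{Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorems~\ref{thm:B} and \ref{thm:A}]
We saw in Section~\ref{sec:prel} that the rank is at most $s$. Let $(U,\pi)$ be a chart of dimension $n$, with $n\le2$ or $n>s-1$. By Theorems~\ref{thm:reduced}, \ref{thm:two} and \ref{thm:top}, for $\mm$-a.e.\ $x\in U$ the blow-up of $\pi$ on every tangent is an isometry onto $V_x$, and it sends the measure to a multiple of $\Leb$. This proves (iii). Choosing $\sfd(x,y)$ as the blow-up scale, it also gives
\[
\lim_{y\to x}\frac{\|\pi(y)-\pi(x)\|_{V_x}}{\sfd(x,y)}=1\qquad\text{for $\mm$-a.e.\ }x\in U .
\]
Fix $\eps>0$ and a countable dense family of norms $\|\cdot\|_i$ on $\R^n$. Almost all of $U$ is covered by the sets $U_{ij}$ of those $x\in U$ such that
\[
(1+\eps)^{-1}\sfd(x,y)\le\|\pi(y)-\pi(x)\|_i\le(1+\eps)\,\sfd(x,y)\qquad\text{whenever }\sfd(x,y)<1/j .
\]
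On subsets of $U_{ij}$ with diameter less than $1/j$ the map $\pi$ is $(1+\eps)$-bi-Lipschitz, and (i) follows by inner regularity. Since $\pi_\sharp(\mm|_U)\ll\Leb$ by \cite{DPMR}, we obtain (ii) as well.

Finally, if $s=N<4$, the rank is $1$, $2$ or $3$, and $3>s-1$. This proves Theorem~\ref{thm:A}.
\end{proof}

\end{document}
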